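\documentclass[11pt,oneside,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{paralist}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\Co}{\mathcal{C}}
\newcommand{\Tu}{\mathcal{T}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\epsilon}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Rm}{Rm}

\title{\bfseries On singular limits of $G_2$-manifolds \\ without vanishing cycles}
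\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent We construct a line segment of finite length in the moduli space of a compact manifold with holonomy $G_2$ along which the curvature blows up, while the diameter and the volume of every nonzero homology class stay bounded above and below. Such segments form an open set. Hence the boundary of a $G_2$-moduli space, unlike that of a K\"ahler cone, is not detected by the vanishing of volumes of cycles. The examples are twisted connected sums containing an associative $S^1\times\PP^1$. We prove that the metrics become singular strictly before the hyperplane on which its volume would vanish.
\end{abstract}

\section{Introduction and motivation}\label{section:intro}

This paper shows that a compact $G_2$-manifold can become singular although none of its homology classes shrinks. We construct a path of metrics with holonomy $G_2$, of finite length in the moduli space, along which the curvature blows up. The diameter and the volume of every nonzero homology class stay bounded above and below, and the cohomology classes of the $3$-forms trace a line segment (Theorem \ref{thm:main}). The same happens along all nearby segments. We start with the background to this question.

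Let $M$ be a compact oriented $7$-manifold with $b^1(M)=0$. A \emph{torsion-free $G_2$-structure} on $M$ is a positive $3$-form $\varphi$ such that $\varphi$ and its Hodge dual $\Theta(\varphi)$ are closed. It determines a Ricci-flat metric $g_\varphi$, for which $\varphi$ and $\Theta(\varphi)$ are calibrations. The calibrated cycles are called \emph{associative} and \emph{coassociative}. The \emph{moduli space} $\M$ is the set of these structures modulo the diffeomorphisms acting trivially on $H^3(M)$. Joyce \cite{joyce96} proved that $\varphi\mapsto[\varphi]$ is a local diffeomorphism $\M\to H^3(M)$. So any line segment starting at $[\varphi]$ lifts to $\M$ for some time, and the basic global problem is to understand what stops it. Langlais \cite{langlais} showed that the volume-normalised $L^2$-metric $\G$ on $\M$ can be incomplete, and asked for a geometric interpretation of the boundary points at finite distance.

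In K\"ahler geometry the corresponding problem has a complete answer. By Yau's theorem, a segment of Ricci-flat K\"ahler metrics on a fixed complex manifold continues as long as the class is K\"ahler. By the Nakai--Moishezon criterion of Demailly and P\u{a}un \cite{dp}, it stops exactly when the volume of some subvariety reaches zero. If the total volume stays positive, these subvarieties are the locus where the metrics degenerate \cite{ct}. Likewise, a non-collapsed sequence of hyperk\"ahler K3 surfaces becomes singular only if the area of a $(-2)$-class tends to zero.

It is natural to expect a similar picture for $\M$, with associative and coassociative cycles in place of subvarieties. Halverson and Morrison \cite{hm1,hm2} have proposed to study the singular limits needed in M-theory in this way. The degenerations given by the constructions of \cite{joyce96,joyce00,jk} fit this picture, since in each of them a homologically nontrivial cycle shrinks. Our result shows that the picture is false in general. In particular there is no criterion of Nakai--Moishezon type for continuing a path in $\M$.

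The examples are twisted connected sums \cite{kovalev,chnp15}. These are made by gluing two products $S^1\times V_\pm$ along a neck of length $T$, where $V_\pm$ are asymptotically cylindrical Calabi--Yau threefolds. A rigid rational curve $P\subset V_+$ gives an associative $S^1\times P$. When $P$ can be flopped, one expects to be able to shrink this associative and reach a space with a circle of nodes \cite{chnp15,hm2}. The heuristic reason why this fails is as follows. After gluing, the area of $P$ is no longer constant along the circle. Up to a factor, it is the real part of a period of the K3 fibres of $V_-$, evaluated on an exponentially small circle in the base. The class $[\varphi]$ records only the mean of this function, whereas the metric can be smooth only if the function is positive.

The closest earlier work is that of G. Chen \cite{chen}. He constructed the nodal Calabi--Yau metrics that we use as models, and found that the obstruction space for gluing them is infinite-dimensional. We detect an obstruction of this kind and show that it constrains all nearby smooth metrics. A related phenomenon is the requirement in the construction of Joyce and Karigiannis \cite{jk} that a harmonic $1$-form have no zeros; see \cite{lm} for its link with the flop.

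We do not describe the degenerating metrics by gluing. Instead we prove an a priori estimate for all smooth metrics in a small ball of $\M$. We measure the failure of such a metric to be a product by the covariant derivative of a harmonic $1$-form. On a $G_2$-manifold this is a $3$-form which is both exact and coexact, so it can be estimated by Stokes' theorem without knowing the metric in the region of high curvature. Sect.~\ref{section:tools} collects some general tools and Sect.~\ref{section:tcs} describes the manifold. In Sect.~\ref{section:neck} we follow the $3$-form along the neck, and in Sect.~\ref{section:area} we prove the a priori estimate. In Sect.~\ref{section:limits} we combine it with the energy formula of \cite{langlais} to obtain the main theorem.

\section{Short paths and split limits}\label{section:tools}

Homology and cohomology have real coefficients unless stated otherwise. For $z\in H_p(M)$, we write $\Vol(z,g)$ for the infimum of the volumes of the real cycles representing $z$. It equals the infimum of the masses of the closed currents in the class, and it is dual to the comass norm on $H^p(M)$ \cite{federer}. Suppose that the derivative of $[\varphi_\tau]$ along a path in $\M$ is constant and Poincar\'e dual to $\pm z\in H_4(M)$. Then \cite[Prop.~1 and Sect.~4]{langlais} bound the energy of the path:
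\begin{equation}\label{eq:energy}
\int\G(\dot\varphi_\tau,\dot\varphi_\tau)\,d\tau\le 2\sup_\tau\frac{\Vol(z,g_{\varphi_\tau})}{\Vol(\varphi_\tau)}.
\end{equation}

We write $v(y,r)$ for the volume of the ball $B_r(y)$ divided by the Euclidean value. By the Bishop--Gromov inequality it is nonincreasing in $r$. We use freely the standard theory of non-collapsed Ricci-flat limits: volume convergence, the cone and almost splitting theorems \cite{cc96,cc}, smooth convergence near points where $v$ is close to $1$ \cite{anderson}, and the fact that the singular set has codimension at least four \cite{cn}.

A smooth path in $\M$ lifts to a family $\varphi_\tau$ such that $\dot\varphi_\tau$ is harmonic for $g_\tau=g_{\varphi_\tau}$. We call such a family \emph{horizontal}. The first lemma says that a short path changes the metric very little wherever the geometry is initially bounded.

\begin{lem}\label{lem:stability}
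For each $r>0$ there are constants $c,C_k>0$ with the following property. Let $\{\varphi_\tau\}_{\tau\in[0,1]}$ be a horizontal family of length $L$, with $L\Vol(\varphi_0)\le c$. Suppose that $g_0$ has injectivity radius at least $r$ at $y$, and $|\Rm|\le r^{-2}$ on $B_r(y)$. Then
\[
|\nabla^k(\varphi_\tau-\varphi_0)|(y)\le C_k\,L\Vol(\varphi_0)\qquad\text{for all }k\ge0.
\]
\end{lem}

\begin{proof}
We may take $r=1$. Put $L'=L\Vol(\varphi_0)$. The component of a harmonic $3$-form along $\varphi$ is constant, so the volume form changes only by a constant factor $e^{O(L)}$. The $L^1$- and $L^2$-norms of $\dot\varphi_\tau$ have integral at most $CL'$ over $[0,1]$. Let $\bar d_\tau$ be the minimum of $1$ and the distance function of $g_\tau$. The segment inequality \cite{cc96} gives $\int_{M\times M}|\del_\tau\bar d_\tau|\le C\int_M|\dot g_\tau|$, and therefore
\[
\int_{M\times M}|\bar d_\tau-\bar d_0|\le CL'.
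\]

Let $B$ be the closed $g_0$-ball of radius $1/4$ about $y$. Given a small $\eps_0$, choose $r_1$ such that $v(\cdot,r_1)\ge1-\eps_0$ on $B$ for $g_0$. As long as $g_\tau\le2g_0$ on $B$, each $x\in B$ is within $g_\tau$-distance $\eps_0r_1$ of a point $x'\in B$ with $\int_M|\bar d_\tau-\bar d_0|(x',\cdot)\le C(\eps_0)L'$. For small $L'$ it follows that $v(x,(1+2\eps_0)r_1)\ge1-C\eps_0$ for $g_\tau$. By \cite{anderson}, $g_\tau$ has bounded geometry on a ball of definite size about $x$. Elliptic estimates now give $|\nabla^k\dot\varphi_\tau|\le C_k\|\dot\varphi_\tau\|_{L^2}$ on $B$. Integrating in $\tau$ shows that the inequality $g_\tau\le2g_0$ persists, and proves the estimate.
\end{proof}

Next we record the identity behind all our estimates. We identify $1$-forms with vector fields.

\begin{lem}\label{lem:hessian}
Let $\xi$ be a closed and coclosed $1$-form on a $G_2$-manifold, and put
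\[
\omega=\xi\lrcorner\varphi,\qquad\psi=\xi\lrcorner\Theta(\varphi),\qquad H=d\omega.
\]
Then $H\in\Omega^3_{27}$, $*H=-d\psi$ and $|H|^2=2|\nabla\xi|^2$. In particular $H$ is closed and coclosed.
\end{lem}

\begin{proof}
By Cartan's formula, $H=\mathcal L_\xi\varphi$ and $d\psi=\mathcal L_\xi\Theta(\varphi)$. As $\varphi$ is parallel, $H$ is obtained by letting the symmetric trace-free endomorphism $\nabla\xi$ act on $\varphi$. This action identifies such endomorphisms with $\Lambda^3_{27}$ and doubles squared norms. On $\Lambda^3_{27}$ the derivative of $\Theta$ is $-*$ \cite[Ch.~10]{joyce00}.
\end{proof}

Let $\Co=\{z_1z_2=z_3z_4\}\subset\C^4$ be the conifold with its Calabi--Yau cone metric. We denote its radius by $r$, its link by $Y\simeq S^2\times S^3$, and the level sets of $r$ by $Y_r$. The link is homogeneous, so $|\Rm|=c_0r^{-2}$ for a constant $c_0>0$. The volume ratio at the vertex is $16/27$. The smoothing $T^*S^3$ and the two small resolutions $N_\pm$ carry explicit Calabi--Yau metrics asymptotic to $\Co$ \cite{cdlo}.

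Let $x_\pm$ be the pull-back of the round unit area form under the projection $N_\pm\to\PP^1$. On $\Co\setminus\{0\}$, the form $\eta_2=\frac12(x_+-x_-)$ is a primitive $(1,1)$-form cohomologous to $x_+$. It is pulled back from a harmonic form on $Y$. We let $\eta_3$ be the pull-back of the harmonic $3$-form with $\int_Y\eta_2\wedge\eta_3=1$.

\begin{lem}\label{lem:split}
Let $\R\times N$ be a pointed limit of complete $G_2$-manifolds in which all balls have $v\ge16/27$. Then, up to scale, $N$ is $\C^3$, $\Co$, the smoothing of $\Co$ or a small resolution of $\Co$, with the metrics above.
\end{lem}

\begin{proof}
Consider a tangent cone of $N$, at a point or at infinity. Suppose that its link is singular. Taking iterated tangent cones, we find a singular limit $\R^j\times C(Y')$ with $j\in\{2,3\}$, $Y'$ smooth and $v\ge16/27$. If $j=3$ then $Y'$ is an Einstein $3$-manifold. If $j=2$ then the cross product of the two flat directions is a parallel vector field on the cone $C(Y')$, which is therefore flat. In both cases $Y'$ is a nontrivial quotient of a round sphere, so $v\le1/2$ at the vertex, a contradiction.

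Hence the tangent cone is a Calabi--Yau cone with smooth link. Its volume ratio is $1/27$ of the normalised volume of its vertex \cite{hs,lixu}. A singular klt threefold point has normalised volume at most $16$, with equality only for the node \cite{liuxu}. The Reeb field and the cone metric are unique up to automorphism \cite{lixu,ns}. So the tangent cone is $\C^3$ or $\Co$.

If $N$ has a singular point, equality holds in the Bishop--Gromov inequality and $N=\Co$. If $N$ is smooth and not flat, it has quadratic curvature decay, so it converges to $\Co$ at a polynomial rate \cite{sz}. By \cite[Th.~C]{ch} it is the smoothing or a small resolution.
\end{proof}

\section{Twisted connected sums close to a flop}\label{section:tcs}

Consider the lattice with basis $h_+,l,h_-$, where
\[
h_+^2=h_-^2=4,\qquad h_+\cdot l=1,\qquad l^2=-2,\qquad h_-\cdot h_+=h_-\cdot l=0.
\]
The class $\delta=h_+-4l$ generates the orthogonal complement of $h_\pm$, and $\delta^2=-36$. Embed this lattice primitively in the K3 lattice, and choose a very general real class of square $4$ orthogonal to it. No $(-2)$-class is orthogonal to this class and to $h_\pm$. So there is a K3 surface $S$ with a hyperk\"ahler triple $(\omega_+,\omega_-,\omega_0)$ such that $[\omega_\pm]=h_\pm$ and $[\omega_0]$ is the chosen class. We also write $\delta$ for the harmonic representative of $\delta$, which is anti-self-dual.

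Let $S_+$ and $S_-$ be the complex surfaces with holomorphic $2$-forms $\omega_-+i\omega_0$ and $\omega_+-i\omega_0$. Their Picard lattices are $\langle h_+,l\rangle$ and $\langle h_-,\delta\rangle$. Neither contains an isotropic class of degree $1$ or $2$: the first has discriminant $-9$, and in the second all degrees are divisible by $4$. By \cite{sd}, both surfaces are smooth quartics $S_\pm=\{F_\pm=0\}\subset\PP^3$, and $l$ is the class of a line in $S_+$.

Let $G_-$ be a general quartic. Let $V_-$ be the complement of the fibre $S_-$ in the total space of the pencil spanned by $F_-$ and $G_-$. By Griffiths' description of the cohomology of a hypersurface, the derivative of the period point of the fibres at $S_-$ is a general primitive $(1,1)$-class $\kappa_0$. So we may assume that
\begin{equation}\label{eq:ks}
\kappa_0\cdot\delta\neq0.
\end{equation}

The class $4h_+-l=3h_++(h_+-l)$ is very ample. So there is a quartic $G_+$ which cuts out on $S_+$ the line and a smooth curve meeting it transversely in six points. The total space
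\[
Z_0=\{w_0F_+=w_1G_+\}\subset\PP^3\times\PP^1
\]
has six nodes, none of them on the fibre $S_+$. Blowing up $\PP^3$ along the line and then along the other curve gives a projective small resolution $Z_+\to Z_0$, with exceptional curves $P_1,\dots,P_6$. Let $V_0$ and $V_+$ be the complements of $S_+$ in $Z_0$ and $Z_+$. Restriction identifies $H^2(V_+;\Z)$ with $\langle h_+,l\rangle$, and we have $h_+\cdot P_j=0$ and $l\cdot P_j=-1$. Hence
\begin{equation}\label{eq:curves}
\delta\cdot P_j=4,\qquad [P_j]=-\tfrac19\PD_S(\delta)\quad\text{in }H_2(V_+).
\end{equation}

Perturbing $G_+$ gives a projective smoothing of $Z_0$ with smooth total space, compatible with the fibration and the holomorphic volume form. In this situation, \cite[Th.~1.1]{chen}, which builds on \cite{hhn,hs}, gives an asymptotically cylindrical Calabi--Yau metric on $V_0$ in the class $h_+$. In a holomorphic chart at each node it differs from the metric of $\Co$ by $O(r^\nu)$, with the corresponding bounds on derivatives, for some small $\nu>0$. We choose these charts so that $V_+$ is locally $N_+$, and extend $r$ to a positive function which is constant far from the nodes. We denote the coordinates on the end by $t\ge-1$ and $\vartheta\in S^1_\vartheta$, and extend $t$ by $-1$.

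Fix a large number $R$, and put $\lambda=1/R$ and $S^1_\theta=\R/2\pi R\Z$. Let $z=e^{-\lambda(t_-+i\theta)}$ be a holomorphic coordinate on the base of the second pencil, vanishing at $S_-$. It will be normalised in Lemma \ref{lem:leading}. By \cite{hhn}, $V_-$ has a Calabi--Yau metric in the class $h_-$ asymptotic to $dt_-^2+d\theta^2+g_S$. After scaling $z$, we may assume that these coordinates are defined for $t_-\ge-1$ and that $|d\theta|\le3/2$ there. If we set $t=T-t_-$, the product $G_2$-structures on
\[
M_+=S^1_\theta\times V_0\qquad\text{and}\qquad M_-=S^1_\vartheta\times V_-
\]
are exponentially asymptotic to the same form
\begin{equation}\label{eq:cyl}
dt\wedge d\vartheta\wedge d\theta+d\theta\wedge\omega_++d\vartheta\wedge\omega_-+dt\wedge\omega_0.
\end{equation}
By the \emph{model} we mean $M_+$ on $\{t\le T/2\}$ and $M_-$ on the rest.

To obtain smooth metrics near the model, we resolve the nodes. For small $a\ge0$, let $\omega_+^a$ be the Ricci-flat K\"ahler form on $S_+$ in the class $\sqrt{1+9a^2}\,h_++a\delta$, which has square $4$. The next lemma is a standard gluing construction; compare \cite{as,benabida} in the compact case.

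\begin{lem}\label{lem:resolution}
For small $a>0$, there is a Calabi--Yau structure on $V_+$ giving area $4a$ to each $P_j$. It is exponentially asymptotic, uniformly in $a$, to the cylinder defined by $(\omega_+^a,\omega_-,\omega_0)$. Its curvature is at most $C/a$ and its injectivity radius at least $ca^{1/2}$. On each region $\{r\ge\sigma\}$ it differs from the structure of $V_0$ by $O(a)$ in every $C^k$-norm.
\end{lem}

\begin{proof}
We use functions of the form $f_0+c_1t$, where $f_0$ lies in the weighted $C^{2,\alpha}$-space of functions which are $O(r^{-1})$ at the nodes and $O(e^{-ct})$ on the end, for a small $c>0$. The Laplacian of $V_0$, from this space to the corresponding weighted $C^{0,\alpha}$-space, has index zero \cite{lmc}. An element of its kernel is bounded at the nodes, has $c_1=0$ by Stokes' theorem, and then vanishes by integration by parts. So the Laplacian is invertible.

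By the $\del\bar\del$-lemma on $S_+$ and near the $P_j$, there are closed $(1,1)$-forms $\zeta_a$ on the smooth part of $V_0$ which equal $4a\eta_2$ near the nodes and are asymptotic to $\omega^a_+-\omega_+$. We take them smooth in $a$, with $\zeta_0=0$. The trace of $\del_a\zeta_a|_{a=0}$ is $O(r^{\nu-2})$ at the nodes, since $\eta_2$ is primitive, and it decays exponentially on the end. So we can make this trace vanish by adding $a\,i\del\bar\del f$ to $\zeta_a$, where $f$ is a constant plus $O(r^\nu)$ at each node.

Put $\rho=a^{1/2}$. The explicit K\"ahler form of area $4a$ on $N_+$ is $\omega_\Co+4a\eta_2+i\del\bar\del\,O(\rho^4r^{-2})$. Add $\zeta_a$ to the K\"ahler form of $V_0$, and interpolate between the two potentials at $r_a=\rho^{1-\eps_0}$, for a small $\eps_0>0$. Replace $r$ by $(r^2+\rho^2)^{1/2}$ in the weights. The Ricci potential of the resulting form is $O(r^\nu)$ for $r\le r_a$ and $O(\rho^4r^{-4}e^{-ct})$ for $r\ge2r_a$, and is bounded by the sum of these in between. Its weighted norm is therefore $O(r_a^{3+\nu}+\rho^4r_a^{-1})=O(\rho^{3+\eps_0})$.

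The inverse of the Laplacian is bounded independently of $a$. Otherwise, rescaling would give a nonzero harmonic function which either lies in the space above on $V_0$, or is $O(r^{-1})$ on $\Co$ or on $N_+$, and there are none. The quadratic term of the Monge--Amp\`ere equation has norm $O(\rho^{-3})$. The contraction principle gives a solution of norm $O(\rho^{3+\eps_0})$, and the estimates follow by elliptic regularity.
\end{proof}

The forms $\omega^a_+-i\omega_0$ define a smooth family of quartics through $S_-$. By the implicit function theorem, the Calabi--Yau structure of $V_-$ extends to a smooth family of structures matching those of Lemma \ref{lem:resolution}. We take
\[
a=e^{-\sqrt T}
\]
and form the twisted connected sum $M$, cutting off the forms near $t=T/2$ as in \cite[Sect.~3]{chnp15}. The two polarising lattices are perpendicular and their sum is primitive. So by \cite[Sect.~4]{chnp15}, $M$ is $2$-connected and its homology is torsion-free. In particular, all torsion-free $G_2$-structures on $M$ have holonomy $G_2$.

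The glued $3$-form is closed, and its torsion is $O(e^{-cT})$ with all derivatives. Joyce's existence theorem \cite[Th.~11.6.1]{joyce00} requires the injectivity radius to be at least a constant times some small scale $\rho$, the curvature to be $O(\rho^{-2})$, and the torsion to be $O(\rho^4)$ in suitable norms. It then gives a cohomologous torsion-free structure within $O(\rho^{1/2})$ in $C^0$. We apply it with $\rho=e^{-c'T}$ for a small $c'$, and call the result $\varphi^T$. By elliptic regularity, $\varphi^T$ differs from the model by $O(a)$ in every $C^k$-norm on each region $\{r\ge\sigma\}$. The six cycles $S^1_\theta\times P_j$ represent a single class $\Gamma\in H_3(M)$, and
\begin{equation}\label{eq:period}
\langle[\varphi^T],\Gamma\rangle=8\pi Ra.
\end{equation}

Let $\B_T\subset\M$ be the open ball of radius $T^{-3}$ about $\varphi^T$. We represent its points by the endpoints of horizontal families of length less than $T^{-3}$ starting at $\varphi^T$. Note that this radius is much larger than any power of $a$.

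\begin{lem}\label{lem:ball}
Let $T_i\to\infty$ and $\varphi_i\in\B_{T_i}$.
\begin{enumerate}[(i)]
\item On each region $\{r\ge\sigma\}$, $\varphi_i$ differs from the model by $O(T_i^{-2})$ in every $C^k$-norm.
\item With base points in $\{t=0\}$, the manifolds $(M,\varphi_i)$ converge to $M_+$ in the pointed Gromov--Hausdorff sense.
\item On $\{t\le T_i\}$ there is a closed and coclosed $1$-form $\xi_i$ cohomologous to $d\theta$, such that $|\xi_i|\le2$ everywhere and $\xi_i-d\theta\to0$ in every $C^k$-norm on each region $\{r\ge\sigma\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\Vol(\varphi^T)=O(T)$, (i) follows from Lemma \ref{lem:stability}.

For (ii) we argue as in \cite{rz}. The region $\{r\le\sigma\}$ has volume $O(\sigma^6)$. By the Bishop--Gromov inequality, all its points are close to $\{r\ge\sigma\}$ when $\sigma$ is small. So any limit $X$ contains the smooth part of $M_+$ as a dense open set. The complement is a Lipschitz image of the singular circles, and has dimension at most one. By \cite[II, Th.~3.7]{cc}, almost every pair of points is joined by a minimising geodesic avoiding it. Hence $X$ is isometric to $M_+$.

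For (iii), we solve $d^*(d\theta+df_\tau)=0$ on $\{t\le T\}$ along the horizontal family, with $f_\tau=0$ on the boundary. The function $\theta$ is harmonic for the product metrics on both sides, so $\|df_0\|_{L^2}=O(e^{-cT})$. Put $\xi_\tau=d\theta+df_\tau$. Differentiating the equation gives
\[
\|d\dot f_\tau\|_{L^2}\le C\sup|\xi_\tau|\,\|\dot g_\tau\|_{L^2}.
\]
As long as $|\xi_\tau|\le2$, it follows from (i) and elliptic estimates that $df_\tau$ is $o(1)$ in $C^k$ on $\{r\ge\sigma\}$, up to the boundary. By the Bochner formula $|\xi_\tau|^2$ is subharmonic, so $|\xi_\tau|\le3/2+o(1)$ everywhere. This argument also applies at $\tau=0$, so the bound $|\xi_\tau|\le2$ holds throughout.
\end{proof}

\section{Propagation along the neck}\label{section:neck}

Let $H_i$ be the $3$-form associated with $\xi_i$ by Lemma \ref{lem:hessian}. On $M_+$ the form $d\theta$ is parallel, but on $M_-$ it is not. In this section we show that this defect crosses the neck and is still present at the singular circles.

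Put $\Sigma=S^1_\theta\times S^1_\vartheta\times S$. Consider a metric of bounded geometry on a part of $\R\times\Sigma$, which differs from the product metric by $O(p(t))$ in $C^2$. Let $H$ be a $3$-form such that $H$ and $*H$ are exact. Write $H=\alpha+dt\wedge\beta$ and $u(t)=(\alpha,\beta)$, and let $n(t)$ be the $L^2$-norm of $H$ on $[t-1,t+1]\times\Sigma$. The operator $A(\alpha,\beta)=(d\beta,d^*\alpha)$ on $\Sigma$ is self-adjoint. Let $u=u_++u_0+u_-$ be the decomposition according to the sign of its eigenvalues.

We take $R$ so large that $\lambda^2$ is below the positive spectrum of the Hodge Laplacian of $S^1_\vartheta\times S$. Then the nonzero eigenvalues of $A$ have modulus at least $\lambda$. The $\lambda$-eigenspace consists of the forms
\[
u_\kappa=\re\big(e^{-i\lambda\theta}(dt-i\,d\theta)\wedge\kappa\big),
\]
where $\kappa$ is a complex harmonic $2$-form on $S$.

On each slice $\alpha$ is exact, and $\beta$ is coexact up to an error $O(p|H|)$. Together with elliptic estimates, this gives
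\begin{equation}\label{eq:ode}
u'=Au+f,\qquad\|f(t)\|+\|u_0(t)\|\le Cp(t)n(t).
\end{equation}
Hence for $t'\le t\le t''$ we have
\begin{equation}\label{eq:duhamel}
\begin{split}
u_+(t)&=e^{(t-t'')A}u_+(t'')-\int_t^{t''}e^{(t-s)A}f_+(s)\,ds,\\
u_-(t)&=e^{(t-t')A}u_-(t')+\int_{t'}^te^{(t-s)A}f_-(s)\,ds.
\end{split}
\end{equation}
For $H=H_i$ there is also a flux inequality:
\begin{equation}\label{eq:flux}
\int_{t\le t_1}|H|^2=\int_{t=t_1}\omega\wedge*H\le C\lambda^{-1}\big(\|u_+(t_1)\|^2+p(t_1)n(t_1)^2\big).
\end{equation}
Indeed, as $*H$ is exact, we may replace $\omega$ by the coexact primitive of $\alpha$, whose norm is at most $\lambda^{-1}\|\alpha\|$. Up to the stated error, the boundary integral is then $\frac12\langle A^{-1}u_+,u_+\rangle+\frac12\langle A^{-1}u_-,u_-\rangle$, and the second term is nonpositive.

\begin{lem}\label{lem:leading}
The coordinate $z$ can be chosen so that the $3$-form associated with $d\theta$ on $M_-$ is $e^{-\lambda t_-}u_\kappa+O(e^{-(\lambda+c)t_-})$, where $c>0$ and $\kappa$ is a nonzero multiple of $\kappa_0$.
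\end{lem}

\begin{proof}
This form $H$ decays exponentially. Inserting a decay rate in \eqref{eq:ode} and \eqref{eq:duhamel} improves it by a fixed amount until it reaches $\lambda$. So the expansion holds for some $\kappa$, and its leading term is $R\re(dz\wedge\kappa)$.

In view of \eqref{eq:cyl}, the condition $H\in\Omega^3_{27}$ forces the self-dual part of $\kappa$ to be a multiple of $\omega_0-i\omega_+$. These multiples are exactly the leading terms produced by the Hessians of the functions $\re(c_1z)$, $c_1\in\C$. So after replacing $z$ by $ze^{c_1z}$ for a suitable $c_1$, we may assume that $\kappa$ is anti-self-dual. The leading term of $\nabla d\theta$ is then a tensor on $S$, and hence $|d\theta|^2=1+o(|z|)$.

Write the holomorphic volume form of $V_-$ as $(d\theta-i\,dt_-)\wedge\Omega_z$, where $\Omega_z$ is a holomorphic $2$-form on the fibre over $z$. The form $\omega$ restricts to this fibre as $|d\theta|^2\re\Omega_z$. Applying Stokes' theorem between fibres gives $R\kappa=\del_z[\Omega_z]|_{z=0}$. This class is of type $(1,1)$, so it is a nonzero multiple of $\kappa_0$.
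\end{proof}

\begin{prop}\label{prop:neck}
The following holds if $R$ is large enough. Let $\varphi_i$ be as in Lemma \ref{lem:ball} and put $\eps_i=e^{-\lambda T_i}$. Then $\|H_i\|_{L^2(t\le0)}=O(\eps_i)$. A subsequence of $H_i/\eps_i$ converges smoothly away from the singular circles to a form $H_\infty$ on $M_+$, and at each node
\[
\lim_{r\to0}\int_{S^1_\theta\times Y_r}e^{i\lambda\theta}H_\infty\wedge\eta_3\neq0.
\]
\end{prop}

\begin{proof}
\emph{Step 1: an estimate for limits.} Let $H_\infty$ be any limit on $M_+$ of multiples of the $H_i$, and suppose that $e^{-\lambda t}u(t)\to u_{\kappa'}$ as $t\to\infty$, for some $\kappa'$. By Fatou's lemma, $\int_{t\le t_1}|H_\infty|^2$ is bounded by the right-hand side of \eqref{eq:flux}, with $p(t)=e^{-ct}$. In this step and in Step 3 we divide all integrals over $M_+$ or $\Sigma$ by $2\pi R$. The constants then depend only on $V_0$.

Put $Q=\sup_{t\ge0}e^{-\lambda t}n(t)$. For $t\ge t_0$, \eqref{eq:ode} and \eqref{eq:duhamel} give
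\begin{equation}\label{eq:plus}
\|u_+(t)-e^{\lambda t}u_{\kappa'}\|+\|u_0(t)\|\le CQe^{(\lambda-c)t},\qquad\|u_-(t)\|\le Cn(t_0)+CQe^{\lambda t-ct_0}.
\end{equation}
Fixing $t_0$ large, independently of $R$, we obtain $Q\le C|\kappa'|+C\|H_\infty\|_{L^2(t\le t_0+2)}$. Now take $t_1=2c^{-1}\log R$, so that $e^{-ct_1}=\lambda^2$ and $e^{\lambda t_1}\le2$. Then \eqref{eq:flux} gives $\|H_\infty\|^2_{L^2(t\le t_1)}\le C\lambda^{-1}|\kappa'|^2+C\lambda Q^2$. For large $R$ we conclude that
\begin{equation}\label{eq:apriori}
Q+\|H_\infty\|_{L^2(t\le t_1)}\le C\lambda^{-1/2}|\kappa'|.
\end{equation}

\emph{Step 2: crossing the neck.} Here $R$ is fixed, and the constants may depend on it. By Lemma \ref{lem:ball}, \eqref{eq:ode} holds for $H_i$ with $p(t)=e^{-ct}+e^{-c(T_i-t)}+T_i^{-2}$. Let $Q_i$ be the maximum of $e^{\lambda(T_i-t)}n(t)$ over $[0,T_i-2]$. For fixed $t_2$, Lemmas \ref{lem:ball} and \ref{lem:leading} show that $e^{\lambda t_2}u(T_i-t_2)$ converges to $u_\kappa+O(e^{-ct_2})$. We apply \eqref{eq:duhamel} with $t'=0$ and $t''=T_i-t_2$. After decreasing $c$, this yields
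\[
\sup_{t_2\le t\le T_i-t_2}\big\|e^{\lambda(T_i-t)}u(t)-u_\kappa\big\|\le\big(Ce^{-ct_2}+o(1)\big)(1+Q_i).
\]

Suppose that $Q_i\to\infty$ along a subsequence. The maximum cannot be attained at bounded $T_i-t$, where $H_i$ converges. By the last inequality it is attained at bounded $t$. By \eqref{eq:flux} and elliptic estimates, $H_i/(Q_i\eps_i)$ then has a nonzero limit as in Step 1, with $\kappa'=0$. This contradicts \eqref{eq:apriori}. So $Q_i$ is bounded, and \eqref{eq:flux} gives the $L^2$-bound. A subsequence of $H_i/\eps_i$ has a limit $H_\infty$ as in Step 1, with $\kappa'=\kappa$.

\emph{Step 3: reaching the nodes.} We rescale $H_\infty$ so that $|\kappa|=1$, and now write $o(1)$ for quantities tending to zero as $R\to\infty$. By \eqref{eq:ks}, $|\kappa\cdot\delta|$ is a positive number independent of $R$. Let $\hat\alpha+d\theta\wedge\hat\beta$ be the average of $e^{i\lambda\theta}H_\infty$ over $S^1_\theta$. On $V_0$ we have
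\[
d\hat\beta=-i\lambda\hat\alpha,\qquad d*\hat\alpha=\pm i\lambda*\hat\beta.
\]
By \eqref{eq:apriori}, the right-hand sides are $O(\lambda^{1/2})$ in $L^2(t\le t_1)$.

Near a node, put $I(r)=\int_{Y_r}\hat\beta\wedge\eta_3$ and $J(r)=\int_{Y_r}*\hat\alpha\wedge\eta_2$. Since $|\eta_2|=O(r^{-2})$, Stokes' theorem gives $|J(r)-J(r')|\le C\lambda^{1/2}r$ for $r'<r$. Moreover $\int|J|^2\,dr/r$ is finite, because $\hat\alpha\in L^2$. Hence $|J(r)|\le C\lambda^{1/2}r$. On the cone, $\eta_3$ is a constant multiple of $*(r^{-1}dr\wedge\eta_2)$, and on $V_0$ this holds up to $O(r^{\nu-3})$. Therefore
\[
|I(r)-I(r')|\le C\lambda\int_0^r|J(s)|\frac{ds}{s}+C\lambda^{1/2}r^\nu\le C\lambda^{1/2}r^\nu.
\]
So $I$ has a limit $I(0)$, and $I(r)=I(0)+o(1)$. We have to show that $I(0)\neq0$.

By \eqref{eq:curves}, the smooth part of $V_0$ carries a closed $2$-form equal to $\delta$ on the end and to $4\eta_2$ near the nodes. It also carries a closed $3$-form equal to $\eta_3$ near the chosen node, to zero near the others, and to a nonzero multiple of $d\vartheta\wedge\delta$ on the end. The latter is dual to a $3$-chain realising the homology in \eqref{eq:curves}. We apply Stokes' theorem with these two forms. Since $\lambda t_1\to0$, we obtain
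\[
\int_{t=t_1}*\hat\alpha\wedge\delta=o(1),\qquad\int_{t=t_1}\hat\beta\wedge d\vartheta\wedge\delta=c_2I(0)+o(1),
\]
where $c_2$ is independent of $R$.

Consider the inner product of $u(t_1)$ with the complex $\lambda$-eigenvector $e^{-i\lambda\theta}(dt-i\,d\theta)\wedge\delta$. As $\delta$ is anti-self-dual, it is a fixed linear combination of these two integrals, up to $o(1)$. By \eqref{eq:plus}, it is also a fixed nonzero multiple of $\kappa\cdot\delta$, up to $o(1)$. Hence $I(0)\neq0$ for large $R$.
\end{proof}

From now on $R$ is fixed so that Proposition \ref{prop:neck} holds.

\section{The area of the exceptional curves}\label{section:area}

Fix a small $r_0$. Let $\Tu=S^1_\theta\times\{r\le r_0\}\subset M$ be the tube around one of the cycles $S^1_\theta\times P_j$. It retracts onto this cycle, and it carries the closed form $x_+$, with $x_+^2=0$. Fix also a $3$-sphere in $\del\Tu$ generating $H_3(Y_{r_0})$. The a priori estimate is the following.

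\begin{prop}\label{prop:apriori}
There are constants $c,C>0$ such that, for all large $T$ and all $\varphi\in\B_T$:
\begin{enumerate}[(i)]
\item $\langle[\varphi],\Gamma\rangle\ge c\,e^{-\lambda T}$;
\item the fixed $3$-sphere bounds a chain in $\Tu$ of $g_\varphi$-volume at most $C$.
\end{enumerate}
\end{prop}

It suffices to show that every sequence as in Lemma \ref{lem:ball} has a subsequence on which (i) and (ii) hold with some constants. We fix such a sequence, drop the index $i$, and pass to subsequences freely. The use of necks and of well-chosen level sets below is in the spirit of \cite{cn,jn}.

Write $\xi=db$, where $b$ takes values in $S^1_\theta$ and converges to $\theta$ on $\Tu$. Define
\[
e(y,r)=\Big(\frac1r\int_{B_r(y)}|H|^2\Big)^{1/2},\qquad w(s,r)=\min\{v(y,r):y\in\Tu,\ b(y)=s\}.
\]
Proposition \ref{prop:neck} gives $e(y,r)\le C\eps r^{-1/2}$. By Lemma \ref{lem:ball}(ii) and the Bishop--Gromov inequality, every blow-up limit based in $\Tu$ has $v\ge16/27$. We fix a sequence $\sigma\to0$, with $\sigma\ge1/T$, which decreases so slowly that all convergence statements on the model remain valid at the scales between $\sigma^2$ and $r_0$. In particular, $w(s,\sigma)\to16/27$ uniformly in $s$.

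We call a sequence of pairs $(s,\rho)$ with $\rho\to0$ \emph{admissible} if the sum of $r^{-2}e(y,r)$ over the scales $r=2^j\rho\in[\rho,r_0]$ tends to zero, uniformly for $y\in\Tu\cap\{b=s\}$. This is automatic if $\rho\ge\eps^{3/8}$, because then $\eps\rho^{-5/2}\to0$. For an admissible pair, the Poincar\'e inequality shows that the average of $|\nabla b|$ over $B_r(y)$ tends to $1$ for all $r\in[\rho,r_0]$. So every blow-up at such a point, at a scale $r\ge\rho$ tending to zero, splits as $\R\times N$. The function $(b-s)/r$ converges to the linear coordinate, and $N$ is one of the spaces in Lemma \ref{lem:split}.

Suppose in addition that $v(y,\rho)\to16/27$. Then at all scales $r\in[\rho,\sigma]$ the blow-ups at $y$ converge to $\R\times\Co$, based at a vertex. We say that there is a \emph{neck} at the level $s$ down to the scale $\rho$. On the smooth part of these blow-ups we define a function $\varrho$ by $|\Rm|=c_0\varrho^{-2}$, and we let $Y_{s,r}\simeq Y$ be the link $\{b=s,\varrho=r\}$. For $r\ge\sigma$ we use the links of the model instead. Put
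\[
k(s,r)=\int_{S^2}\omega,\qquad m(s,r)=\int_{S^3}\psi,
\]
where the spheres generate the homology of $Y_{s,r}$, have volumes $O(r^2)$ and $O(r^3)$, and $\int_{S^2}x_+=1$. Thus $k$ measures the area of the exceptional curve as seen from the scale $r$.

Let $q(s,r)$ be the supremum of $r^3|H|+r^4|\nabla H|+r^5|\nabla^2H|$ over the links $Y_{s,r'}$ with $r/2\le r'\le2r$. By Lemma \ref{lem:hessian} and Stokes' theorem, another choice of spheres changes $k$ by $O(q)$ and $m$ by $O(rq)$. In the same way, using also elliptic estimates and the bound $|\xi|\le2$, we have
\begin{equation}\label{eq:km}
\begin{gathered}
|k(s,r)-k(s,2r)|\le Cq(s,r),\qquad|m(s,r)-m(s,2r)|\le Crq(s,r),\\
q(s,r)\le Ce(y,4r),\qquad|k(s,r)|\le Cr^2,\qquad|m(s,r)|\le Cr^3.
\end{gathered}
\end{equation}

The next lemma describes the inner end of a neck. It is here that the topology of the tube is used.

\begin{lem}\label{lem:core}
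Let $(s,\rho)$ be admissible, and suppose that $w(s,\rho)\to w_0<1$. If $\Lambda\to\infty$ and $\Lambda\rho\le\sigma$, then there is a neck at the level $s$ down to the scale $\Lambda\rho$. If moreover $w_0>16/27$ and $\Lambda$ grows slowly enough, then $k(s,\Lambda\rho)\ge c\rho^2$ for some $c>0$, and part (ii) of Proposition \ref{prop:apriori} holds.
\end{lem}

\begin{proof}
Let $y$ realise $w(s,\rho)$, and let $\R\times N$ be the blow-up at $y$ at the scale $\rho$. Since $w_0<1$, $N$ is not flat, so it is asymptotic to $\Co$. Hence $v(y,\Lambda\rho)\to16/27$, which is the first claim.

Now let $w_0>16/27$. Every point of $\{0\}\times N$ is a limit of points of $\{b=s\}$, by the intermediate value theorem. So $N\neq\Co$, and $N$ is a smoothing or a small resolution. Along the neck, the charts at two consecutive dyadic scales differ by an automorphism of $\Co$, up to an error $o(1)$. Working inwards from the coordinates of the model, we compose the charts with automorphisms and interpolate between them. This identifies the component $W$ of $\Tu\cap\{b=s\}$ through $y$ with the part $\{r\le r_0\}$ of $T^*S^3$, $N_+$ or $N_-$. On the boundary, the identification is the projection to $Y_{r_0}$.

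The restriction of $x_+$ to $W$ is closed, is not exact on $\del W$, and has $\int_Wx_+^3=0$. This excludes $T^*S^3$, which has no second cohomology. It also excludes $N_-$. Indeed, a flop lowers the cube of a class by the cube of its degree on the flopping curve, so any closed extension $x$ of the boundary values of $x_+$ to $N_-$ has $\int x^3=-1$. Hence $W$ is a part of $N_+$.

The sphere defining $k$ is therefore homologous to the exceptional curve of $N$ with its complex orientation. Since $\rho^{-2}\omega$ converges to the K\"ahler form of $N$, we get $k(s,\Lambda\rho)\ge c\rho^2$ for slowly growing $\Lambda$. Finally, we move the fixed $3$-sphere along $\del\Tu$ to the level $s$, then down the neck, and fill it in $N$. The resulting chain has bounded volume.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:apriori}]
After passing to a subsequence, one of the following holds.
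\begin{enumerate}[(A)]
\item $\sup_sw(s,\eps^{3/8})\to16/27$. We then put $\rho_*=\eps^{3/8}$.
\item There are scales $\rho\ge\eps^{3/8}$, with $\rho\to0$, at which $\sup_sw(s,\rho)$ equals a constant in $(16/27,1)$. We then put $\rho_*=\rho^{3/4}$.
\end{enumerate}
We may assume that $\rho_*\le\sigma^2$. In both cases there is a neck at every level down to the scale $\rho_*$, uniformly in $s$; in case (B) this follows from Lemma \ref{lem:core}. Let $y_s$ be the centres of these necks. They satisfy $d(y_s,y_{s'})\le2\max(|s-s'|,\rho_*)$, for otherwise $y_{s'}$ would converge to a smooth point in a blow-up at $y_s$.

So the necks fit together. The links $Y_{s,r}$ are the fibres of a fibration $(b,\varrho)$ over $S^1_\theta\times[\rho_*/4,\sigma]$. Over a square of size $r$ at height $r$, this fibration is uniformly bi-Lipschitz to the corresponding part of $\R\times\Co$. Let $\Tu_r\subset\Tu$ be the compact region bounded by the hypersurface $\bigcup_sY_{s,r}$, and put $E(r)=\int_{\Tu_r}|H|^2$. In the rest of the proof, norms of functions of $s$ are taken in $L^2(S^1_\theta)$. By elliptic estimates,
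\begin{equation}\label{eq:q}
\|q(\cdot,r)\|\le CE(4r)^{1/2}\le C\eps.
\end{equation}

\emph{Step 1: the period is the integral of $k$.} We claim that if $r\in[\rho_*,\sigma^2]$ and $E(4r)^{1/2}=o(r^3)$, then
\begin{equation}\label{eq:mean}
\langle[\varphi],\Gamma\rangle=\int k(s,r)\,ds+o\Big(\int|k(s,r)|\,ds\Big)+O(r^3).
\end{equation}
Move the sphere $S^2\subset Y_{0,r}$ once around the tube by the flow of $X=\nabla b/|\nabla b|^2$. The tensor $\mathcal L_Xg$ and its first two derivatives, measured at the scale $r$, are $O(r^{-3}q)$. By \eqref{eq:q}, the integral of $r^{-3}q$ over the circle tends to zero. So the metric of the sphere, and the function $\varrho$ on it, change by factors $1+o(1)$. We can therefore close up the swept chain by a chain of volume $O(r^3)$. The resulting cycle represents $\Gamma$, as one sees by pairing it with $db\wedge x_+$. On the sphere at the level $s$, $|\nabla b|$ is $1+o(1)$ and has oscillation $O(r^{-2}q)$. Hence the integral of $X\lrcorner\varphi$ over this sphere is $(1+o(1))k(s,r)+O(q(s,r))$. This proves \eqref{eq:mean}.

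\emph{Step 2: case (B).} Apply Lemma \ref{lem:core} at a level $s_0$ which nearly realises the supremum. This gives (ii), and $k(s_0,\Lambda\rho)\ge c\rho^2$. To compare with another level $s$, we go up the neck at $s_0$, along $\del\Tu$, and down the neck at $s$. By \eqref{eq:km}, $k$ changes by $O(\eps\rho^{-1/2})=o(\rho^2)$. Hence $k(s,\rho_*)\ge c\rho^2/2$ for all $s$. We have $\rho_*^3=\rho^{9/4}\ge\eps^{27/32}$, so \eqref{eq:mean} applies with $r=\rho_*$. It gives $\langle[\varphi],\Gamma\rangle\ge c'\rho^2\ge c'\eps$, which proves (i).

\emph{Step 3: decay of the energy in case (A).} Summing \eqref{eq:km} from the scale $\rho_*$ and using \eqref{eq:q}, we find
\begin{equation}\label{eq:m}
\|m(\cdot,r)\|\le C\rho_*^3+CrE(4r)^{1/2}.
\end{equation}
We use this to find a small primitive of $*H$ on the shell $U=\{r\le\varrho\le2r\}$. Cover the circle by a cyclic chain of intervals of length about $r$, where consecutive intervals overlap in a third of their length. Let $U_j\subset U$ be their preimages under $b$. Each $U_j$, and each overlap, is uniformly bi-Lipschitz to the product of $Y$ with a square, scaled by $r$.

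By the Poincar\'e inequality for forms on this product, there are $3$-forms $\psi_j$ on $U_j$ such that $\psi-\psi_j$ is exact and
\[
\sum_j\|\psi_j\|_{L^2}^2\le Cr^2E(4r)+C\|m(\cdot,r)\|^2.
\]
Here the last term accounts for $H^3(Y)$. On each overlap we can write $\psi_j-\psi_{j+1}=d\mu_j$ with $\|\mu_j\|_{L^2}\le Cr\|\psi_j-\psi_{j+1}\|_{L^2}$. Let $\chi_j$ be a cut-off function going from $0$ to $1$ across the overlap. The forms $\psi_j-d(\chi_j\mu_j)$ patch together to a form $\psi'$ on $U$. By \eqref{eq:m}, it satisfies
\[
d\psi'=d\psi,\qquad\|\psi'\|_{L^2(U)}\le C\rho_*^3+CrE(4r)^{1/2}.
\]

Let $\chi$ be a cut-off function equal to $1$ near $\Tu_r$ and supported in the interior of $\Tu_{2r}$. As $H$ is exact and $\psi-\psi'$ is closed, Stokes' theorem gives
\begin{align*}
E(r)\le\int\chi|H|^2&=\Big|\int d\chi\wedge H\wedge\psi\Big|=\Big|\int d\chi\wedge H\wedge\psi'\Big|\\
&\le C\big(E(4r)-E(r)\big)^{1/2}\big(E(4r)^{1/2}+\rho_*^3r^{-1}\big).
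\end{align*}
We now use Widman's hole-filling argument. By Young's inequality, $E(r)\le4^{-2\gamma}E(4r)+\rho_*^6r^{-2}$ for some $\gamma>0$. Iterating gives
\[
E(r)\le C(r/\sigma)^{2\gamma}\eps^2+C\eps^{9/4}r^{-2}\qquad\text{for }\rho_*\le r\le\sigma.
\]
In particular, there is a constant $\mu\in(0,1/100)$ such that
\begin{equation}\label{eq:decay}
E(\eps^{1/10})\le\eps^{2+4\mu}.
\end{equation}
The last two estimates also show that the sum of $E(4r)^{1/2}$ over the dyadic scales in $[\rho_*,\sigma^2]$ is $o(\eps)$.

Put $r_1=\eps^{(1+\mu)/3}$ and $k(s)=k(s,r_1)$. By \eqref{eq:km} and \eqref{eq:q}, we have $\|k-k(\cdot,\sigma^2)\|=o(\eps)$. Up to another such error, $k(\theta,\sigma^2)$ is the integral of $\omega\wedge\eta_3$ over the link $\{\theta\}\times Y_{\sigma^2}$ of the model. Integrating by parts in $\theta$ and using Proposition \ref{prop:neck}, we obtain
\begin{equation}\label{eq:fourier}
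\int|k|\,ds\ge\Big|\int e^{i\lambda s}k(s)\,ds\Big|\ge c\eps.
\end{equation}
Comparing with the scale $r_0$ by \eqref{eq:km} and \eqref{eq:q}, we also see that $\|k-k_0\|\le C\eps\log(1/\eps)$ for some constant $k_0$.

\emph{Step 4: positivity in case (A).} Call a level $s$ \emph{good} if, for all $r>0$, the integral of $|H|^2$ over $\Tu_{\eps^{1/10}}\cap\{|b-s|\le r\}$ is at most $\eps^{2+2\mu}r$. By \eqref{eq:decay} and the Hardy--Littlewood maximal inequality, the other levels have measure $O(\eps^{2\mu})$. By \eqref{eq:fourier} and the bound on $k-k_0$, they contribute a fraction $o(1)$ of $\int|k|$.

Consider any sequence of good levels $s$. As $b$ is $2$-Lipschitz, we have $e(y,r)\le C\eps^{1+\mu}$ for $r\le4r_1$ at all points $y$ of the level which lie in $\Tu_{\eps^{1/10}/2}$. Near the remaining points of the level, elliptic estimates give $|H|\le C\eps^{13/20}$. Hence $(s,\rho_1)$ is admissible for $\rho_1=\eps^{1/2+\mu/4}$. Moreover, by \eqref{eq:km}, the function $k(s,\cdot)$ changes by only $O(\eps^{1+\mu}\log(1/\eps))=o(\eps)$ along any neck between the scales $\rho_1$ and $r_1$.

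Along a subsequence there are two possibilities. If $w(s,\rho_1)\to16/27$, the neck continues down to $\rho_1$, and so $|k(s)|\le C\rho_1^2+o(\eps)=o(\eps)$. Otherwise Lemma \ref{lem:core} applies at some scale between $\rho_1$ and $\rho_*$. Then $k(s)\ge-o(\eps)$, and (ii) holds.

It follows that $k\ge-o(\eps)$ uniformly on the good levels. Together with \eqref{eq:fourier}, this gives
\[
\int k\,ds\ge(1-o(1))\int|k|\,ds\ge c'\eps.
\]
By \eqref{eq:decay} we may apply \eqref{eq:mean} with $r=r_1$, and since $r_1^3=o(\eps)$ we obtain (i). Finally, some good level has $|k(s)|\ge c''\eps$. At that level the second possibility occurs, which proves (ii).
\end{proof}

\section{Singular limits without vanishing cycles}\label{section:limits}

We can now prove the main result.

\begin{thm}\label{thm:main}
There is a compact $2$-connected $7$-manifold $M$ with torsion-free homology, and a smooth family $\{\varphi_\tau\}_{\tau\in[0,1)}$ of torsion-free $G_2$-structures on $M$ whose metrics $g_\tau$ have holonomy $G_2$, with the following properties.
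\begin{enumerate}[(i)]
\item The class $[\varphi_\tau]$ is an affine function of $\tau$, and the path has finite energy and length in $\M$.
\item The volume and the diameter of $g_\tau$ are bounded above and below.
\item There is a constant $C$ such that, for all $\tau$, all $p$ and all $z\in H_p(M)$,
\[
C^{-1}\Vol(z,g_0)\le\Vol(z,g_\tau)\le C\Vol(z,g_0).
\]
The $L^2$-norms on the cohomology of $M$ are also uniformly equivalent.
\item $\sup_M|\Rm(g_\tau)|\to\infty$ as $\tau\to1$.
\end{enumerate}
Moreover, every maximal line segment in $\M$ with nearby initial point and velocity has the same properties, after an affine change of parameter.
\end{thm}

\begin{proof}
Let $M$ be the manifold of Sect.~\ref{section:tcs}. We first prove that for each large fixed $T$, the bounds in (ii) and (iii) hold uniformly on the ball $\B_T$. For (ii) this follows from Lemma \ref{lem:ball}. That lemma also shows that the metrics are uniformly equivalent outside the six tubes.

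The tubes have no cohomology in degree $4$, and their third homology maps onto the line spanned by $\Gamma$. So every class in $H^4(M)$, and every class in the hyperplane $\Gamma^\perp\subset H^3(M)$, has a representative which vanishes on the tubes. These representatives are uniformly bounded for all $\varphi\in\B_T$.

Fix a class $y_0\in H^3(M)$ with $\langle y_0,\Gamma\rangle=1$. For $\varphi\in\B_T$, write $[\varphi]=\langle[\varphi],\Gamma\rangle\,y_0+y_1$ with $y_1\in\Gamma^\perp$. Every $3$-cycle can be moved off the tubes, so $[\varphi]$ and $y_1$ stay in bounded sets. The form $\varphi$ has constant norm, and $\langle[\varphi],\Gamma\rangle\ge ce^{-\lambda T}$ by Proposition \ref{prop:apriori}(i). Hence $y_0$ also has uniformly bounded representatives. Thus the comass norms and the $L^2$-norms on $H^*(M)$ are bounded above. By Poincar\'e duality they are bounded below as well, which gives (iii).

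Next, choose a real $4$-cycle $D$ with $[D]\cdot\Gamma=1$ which meets the tubes in normal discs. This choice can be made independently of $T$, by stretching the neck, and the volume of $D$ outside the tubes is then $O(T)$. Since $H_4(\Tu)=0$, we may replace each disc by any chain in the tube with the same boundary. Proposition \ref{prop:apriori}(ii) therefore gives
\[
\Vol([D],g_\varphi)\le CT\le C'\Vol(\varphi)\qquad\text{for all }\varphi\in\B_T,
\]
where $C$ and $C'$ are independent of $T$.

Let $\{\varphi_\tau\}_{\tau\in[0,\tau_*)}$ be a horizontal family representing the maximal lift to $\B_T$ of the ray
\[
[\varphi^T]-\tau\PD[D],\qquad\tau\ge0.
\]
By \eqref{eq:period} and Proposition \ref{prop:apriori}(i), we have $\tau_*<8\pi Ra$. By \eqref{eq:energy}, the energy of the path is at most $2C'$. So its length is $O(a^{1/2})$, which is less than $T^{-3}/2$ for large $T$. We fix such a $T$. The path stays away from the boundary of $\B_T$, so by maximality it has no limit in $\M$ as $\tau\to\tau_*$.

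Suppose that the curvature were bounded along a sequence $\tau_j\to\tau_*$. By (ii), the injectivity radius would then be bounded below along this sequence. The length of the remaining part of the path tends to zero, so Lemma \ref{lem:stability} would imply that $\varphi_\tau$ converges smoothly to a torsion-free $G_2$-structure. This is a contradiction, and (iv) follows after rescaling the parameter.

Finally, (iii) holds on all of $\B_T$. So the bound for $\Vol([D],g_\varphi)$ persists, with a slightly larger constant, for all classes near $[D]$. The same argument therefore applies to all nearby initial points and velocities.
\end{proof}

Associative cycles, coassociative cycles and $G_2$-instantons each impose a positivity condition on $[\varphi]$ or $[\Theta(\varphi)]$. Along our path all these conditions hold with a uniform margin.

\begin{cor}\label{cor:nakai}
For the family of Theorem \ref{thm:main}, there is a constant $c>0$ such that for all $\tau$:
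\begin{enumerate}[(i)]
\item every integral cycle of positive dimension which is not null-homologous has volume at least $c$, and in particular so does every compact associative or coassociative submanifold;
\item every non-flat $G_2$-instanton on an $SU(n)$-bundle has Yang--Mills energy at least $c$.
\end{enumerate}
Consequently, an upper bound on the diameter and lower bounds on the volumes of all nontrivial integral cycles do not give a curvature bound, even along a line segment in $\M$.
\end{cor}

\begin{proof}
The integral homology of $M$ is a lattice in its real homology, so (i) follows from Theorem \ref{thm:main}(iii). The energy of an instanton is a multiple of $\langle c_2\cup[\varphi],[M]\rangle$, so a non-flat instanton has $c_2\neq0$. The Chern--Weil form is a closed current representing $\PD(c_2)$, whose mass is at most a constant times the energy. So (ii) follows in the same way.
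\end{proof}

We close with some remarks on what has and has not been proved. At the endpoint of our segment, the period of $\Gamma$ lies between $ce^{-\lambda T}$ and $8\pi Re^{-\sqrt T}$. As the neck lengthens, these boundary points therefore approach the expected flop hyperplane $\langle\,\cdot\,,\Gamma\rangle=0$ faster than any power of $T$, but they never lie on it. For large $T$, every Gromov--Hausdorff limit of the family has volume density greater than $1/2$ at all points, by Lemma \ref{lem:ball}. So its singularities are not orbifold singularities.

We have not determined the singular set or the tangent cones. The proof suggests that the null-homologous sphere $\{\theta\}\times P_j$ is pinched at the value of $\theta$ where $k$ is smallest, so that the singular points are isolated. It would be interesting to know whether this is so, and whether some criterion involving null-homologous minimal surfaces can replace the one ruled out here. Our segments fall in the finite-distance case of the trichotomy in \cite[Sect.~4]{langlais}. The question raised there, whether a segment with volume bounded below can have infinite length, is not answered by our argument.

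\end{document}
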